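\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\co}{\colon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Constant Lipschitz type and Lipschitz triviality]
{Constant Lipschitz type, Lipschitz triviality and applications for complex algebraic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{bi-Lipschitz, equisingularity, Lipschitz vector field}

\begin{abstract}
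It is shown that a one-parameter family of complex polynomial map germs whose members have the same bi-Lipschitz contact type is bi-Lipschitz trivial. No uniformity in the parameter is assumed, and the dimension, codimension and singularities are arbitrary. The trivialization is the flow of a Lipschitz vector field, so the zero set satisfies Whitney's conditions along the parameter axis. Moreover, degeneration generates a partial order on Lipschitz types.
\end{abstract}

\maketitle

\section{Introduction}

A complex algebraic germ is given by a polynomial map $F\co(\C^n,0)\to(\C^r,0)$. We say that two such maps $F$ and $F'$ have the same \emph{Lipschitz type} if there are a germ of bi-Lipschitz homeomorphism $h$ of $(\C^n,0)$ and a constant $c$ with
$$c^{-1}|F|\le|F'\circ h|\le c\,|F|.$$
This depends only on the ideals that $F$ and $F'$ generate. It is the bi-Lipschitz equivalence of ideals of \cite{BF}, and it is implied by bi-Lipschitz contact equivalence \cite{BCFR,RV}. The Lipschitz type determines the outer and the inner geometry of the zero set.

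Birbrair, Fernandes and Neumann \cite{BFN} used separating sets to show that inner geometry can jump in a family of constant topology. Lipschitz geometry therefore gives a finer notion of equisingularity than topology does. The first question about any such notion is whether it can be read off the individual members of a family: if the type does not jump, is the family trivial? In topology this is the subject of the L\^e--Ramanujam theorem \cite{LR}. For the outer geometry of plane curves the answer is contained in the work of Pham and Teissier \cite{PT}. Neumann and Pichon \cite{NP} treat isolated surface singularities in $\C^3$; see also \cite{PP}. Both rely on detailed descriptions of germs of low dimension.

Our main result (Theorem \ref{th:main}) is that \emph{if $F_t$ is an algebraic family of polynomial map germs and $F_t$ has the Lipschitz type of $F_0$ for a sequence of values $t\ne0$ tending to $0$, then the family is bi-Lipschitz trivial, by the flow of a Lipschitz vector field.} The given homeomorphisms need not be related to each other. Their Lipschitz constants may tend to infinity and their domains may shrink to a point.

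In particular, a bi-Lipschitz trivial family can always be trivialized by a Lipschitz vector field. Triviality by vector fields is called strong triviality \cite{FR}, and converses of this kind are discussed in \cite{RT}. For right equivalence of smooth functions the converse fails \cite{CT}.

It follows (Corollary \ref{cor:whitney}) that \emph{constant Lipschitz type implies Whitney's conditions}, and hence constancy of the multiplicity and of the polar multiplicities. So the Lipschitz type jumps in every family for which Whitney's conditions fail, as it does in the Brian\c con--Speder family. We also show (Corollary \ref{cor:order}) that \emph{no chain of nontrivial degenerations returns to the Lipschitz type it started from}.

Our hypothesis concerns the equations. We do not settle the corresponding question in which only the zero sets are assumed to be bi-Lipschitz homeomorphic.

The proof has two parts. Sections \ref{sec:strata} to \ref{sec:fields} construct Lipschitz vector fields from the constancy of orders of vanishing along arcs. They use a maximum principle for limits of conormal varieties, together with the selection theorem of Fefferman and Shvartsman \cite{FS}. Sections \ref{sec:types} and \ref{sec:cycles} remove all uniformity: by rescaling and counting, a cycle of degenerations produces another one in lower dimension or at a smaller scale. The use of valued fields and of trees of balls is inspired by Halupczok \cite{Ha} and Halupczok--Yin \cite{HY}. Our conditions on tuples of points are akin to Gaffney's conditions on pairs \cite{Ga}.

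\section{Limit strata}\label{sec:strata}

We use three algebraically closed valued fields with residue field $\C$:
\begin{itemize}
\item the field $P$ of algebraic Puiseux series in $s$;
\item the Hahn field $H=\C((s^\R))$, in which every chain of balls has a common point;
\item a nonprincipal countable ultrapower $K$ of $\C$, whose valuation ring consists of the finite elements.
\end{itemize}
We embed $P$ in $K$ by giving $s$ a positive infinitesimal value. In each field $v$, $\Gamma$, $\OO$, $\mm$ and $\res$ denote the valuation, value group, valuation ring, maximal ideal and residue map. The valuation of a vector is the least valuation of an entry. The closed and open balls of \emph{depth} $\rho$ are
$$B(a,\rho)=\{x\mid v(x-a)\ge\rho\},\qquad B^\circ(a,\rho)=\{x\mid v(x-a)>\rho\}.$$
After rescaling, the open balls of depth $\rho$ in $B(a,\rho)$ correspond to the points of complex affine space. For $p\in\C^n$ put $\mu(p)=p+\mm^n$.

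Recall the following facts about the first-order language of valued fields \cite{HHM}. A statement with parameters in $P$ holds in all three fields or in none; we call this \emph{transfer}. Definable subsets of $\Gamma^m$ are semilinear with rational slopes, and definable subsets of the residue space $\C^m$ are constructible. The finite members of a definable family of such sets have bounded size. A definable map $\C^m\to\Gamma$ has finite image.

For a variety $A\subset H^M$ of pure dimension and $w\in\R^M$, let $A_w=\res(s^{-w}A\cap\OO^M)$, where $s^{-w}$ acts diagonally. For a complex variety $C$ we define the \emph{degeneration} $C_u$ by extending scalars. If $u\in\Z^M$, then $C_u$ is invariant under the one-parameter group of weight $u$, and under every diagonal torus that preserves $C$. We need three standard properties.
\begin{itemize}
\item[(R1)] $A_w$ is a closed subvariety of $\C^M$, empty or of the same pure dimension as $A$. It is constant on the cells of a finite polyhedral partition of $\R^M$, and $A_{w+\delta u}=(A_w)_u$ for all small $\delta>0$.
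\item[(R2)] If $L$ is an affine hyperplane and $L_0$ contains no component of $A_0$, then $(A\cap L)_0=A_0\cap L_0$.
\item[(R3)] If $A$ is a conormal variety, then $A_0$ is a finite union of conormal varieties.
\end{itemize}
For (R1) see \cite{Gu} and \cite[\S\S2.4, 2.5]{MS}. Over $P$ the other two concern families over a curve, where they are Krull's principal ideal theorem and the principle of Lagrangian specialization \cite{LT}. They pass to $H$ by transfer.

\begin{definition}
Let $G\co H^N\to H^r$ be polynomial and let
$$\Lambda=\{(x,G(x);\xi,\lambda)\mid \xi+\lambda\,dG(x)=0\}$$
be the conormal variety of its graph. The \emph{limit strata} of $G$ are the irreducible varieties $C\subset\C^N_x\times\C^r_y$ whose conormal varieties $T^*_C$ are the components of $\Lambda_0$. The \emph{center} of an irreducible variety $C\subset\C^N\times\C^r$ is the closure of its projection to $\C^N$. We call $C$ \emph{critical} if it is not invariant under scaling of $y$.
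\end{definition}

Let $C$ be a limit stratum. The degeneration $(T^*_C)_{(u,-u)}$ is a union of conormal varieties, and it projects onto $C_u$. So (R1) gives:
\begin{itemize}
\item[(D)] For small $\delta>0$, each component of $C_u$ is a limit stratum of the map whose graph is that of $G$ rescaled by $s^{-\delta u}$.
\end{itemize}

The next lemma is our maximum principle. Write $x=(x',x'')$, where $x''$ may be absent, and let $\C^*$ act by $\nu\cdot x=(\nu x',x'')$. Let $C_{(\alpha,\beta)}$ be the degeneration with weight $\alpha$ on $x'$, weight $0$ on $x''$ and weight $\beta$ on $y$. Put $C^\uparrow=C_{(0,-1)}$.

\begin{lemma}\label{le:max}
Let $C$ be irreducible and critical, with center $W$, and suppose that $C^\uparrow$ is invariant under this action. Then so is $W$.

Suppose also that $W\not\subset\{x'=0\}$, and let $q\in\Q$ be such that $C_{(\alpha,\beta)}$ has no critical component with center $W$ when $\alpha\ne0$ and $\beta\ne q\alpha$. Then $C$ is invariant under $(x,y)\mapsto(\nu\cdot x,\nu^qy)$.
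\end{lemma}

\begin{proof}
The first claim holds because $C^\uparrow$ projects onto $W$. Hence all the degenerations $C_{(\alpha,\beta)}$ lie over $W$, and there are finitely many of them. Let $D$ be the union of their noncritical components, and put $e=\dim C-\dim W$. For general $x\in W$ the fibre $D_x$ is a cone of dimension at most $e$, and every component of a degeneration that meets $\{x\}\times\C^r$ has center $W$. A general linear subspace $L\subset\C^r$ of codimension $e$ then meets $D_x$ at most in $0$.

Since $C$ is critical, the cone over $C_x$ has dimension $e+1$, so $L$ meets $C_x\setminus\{0\}$. Thus the irreducible variety of triples $(x,y,L)$ with $(x,y)\in C$ and $0\ne y\in L$ dominates both $C$ and the variety of pairs $(x,L)$. Take a general triple. The set $\{(\nu,y')\mid(\nu\cdot x,y')\in C\}$ has dimension at least $e+1$ at $(1,y)$. So it contains an irreducible curve through $(1,y)$ on which $y'\in L$.

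At a point of the smooth completion of this curve, let $\alpha$ and $\beta$ be the orders of $\nu$ and $y'$. The leading coefficients give a point $(\nu_0\cdot x,y_0)\in C_{(\alpha,\beta)}$ with $\nu_0\neq0$ and $0\ne y_0\in L$. If $\alpha=0$ and $\beta<0$, then $(x,y_0)\in C^\uparrow\subset D$, which is impossible. If $\alpha\ne0$, the homogeneity of $C_{(\alpha,\beta)}$ gives a point $(x,y_1)$ on it with $0\ne y_1\in L$. This point is not in $D$, so $\beta=q\alpha$.

Hence $\beta\ge q\alpha$ at every point. If $q=a/b$ with $b>0$, the functions $(y'_i)^b/\nu^a$ have no poles and are constant. The curve is therefore the orbit of $(1,y)$. So $C$ contains the orbit of its general point.
\end{proof}

\section{Critical levels}\label{sec:levels}

Let $G\co H^N\to H^r$ be a nonzero polynomial map and $B=B(a,\rho)$. The \emph{strata of $B$ at level $\eta$} are the limit strata of $s^{-\eta}G(a+s^\rho x)$. Another choice of $a\in B$ only translates them. We call $\eta$ a \emph{critical level} of $B$ if one of them is critical. By (R1), the strata are locally constant in $\eta$ off a finite set.

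\begin{theorem}\label{th:levels}
Fix $N$, $r$ and the degree of $G$. There is a first-order definition of a finite set $\Phi_G(B)\subset\Gamma$, for closed balls $B$ of positive depth, such that:
\begin{enumerate}
\item it uses only the ordered group $\Gamma$ and the functions $v(x-x')$ and $v(G(x))$ on $B$;
\item over $H$, every critical level of $B$ belongs to $\Phi_G(B)$.
\end{enumerate}
\end{theorem}

By (1), in each of our fields $\Phi_G(B)$ is preserved by any isometry of balls that preserves $v\circ G$. The isometry need not be definable.

\begin{proof}
By descending induction on $d$ we define sets $\Phi^d(B)$ satisfying (1) and containing the levels at which $B$ has a critical stratum with center of dimension at least $d$. Then we put $\Phi_G=\Phi^0$.

Let $\sigma=\min_Bv\circ G$. For $\eta\le\sigma$ the only stratum is the graph of the reduced map, which is zero if $\eta<\sigma$. For $\eta>\sigma$ all centers lie in the zero set of the reduced map of level $\sigma$. So we take $\Phi^N(B)=\{\sigma\}$.

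Now let $d<N$ and write $\Phi=\Phi^{d+1}$. For a point $c$ consider the set
$$\{(\rho,\eta)\mid\eta\in\Phi(B(c,\rho))\}.$$
Call $\rho$ a \emph{bend} of $c$ if there is no open interval around $\rho$ over which this set is a disjoint union of graphs of affine functions. The number of bends is bounded independently of $c$.

An open ball $b$ of depth $\rho$ is \emph{$d$-trivial} if there is a $d$-dimensional subspace $T\subset\C^N$ such that all strata of all closed balls in $b$ are invariant under translation by $T$. It is \emph{$\eta$-critical} if $\eta$ is a critical level of $B(c,\rho+\delta)$ for $c\in b$ and all small $\delta>0$.

\smallskip
\emph{Step 1. Let $C$ be a critical stratum of $B(a,\rho)$ at level $\eta$, with center $W$. The open ball $b$ corresponding to a general point $x\in W$ is $\eta$-critical and $(\dim W)$-trivial.}

Take $x$ as origin. The fibre of $C_{(1,0)}$ over $0$ is $C_x$, which is not a cone. So $b$ is $\eta$-critical by (D).

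Let $\Lambda'$ be the finite union of the conormal varieties of the strata of $B(a,\rho)$ at all levels. The form $\xi\,dx+\lambda\,dy$ vanishes on every smooth subvariety of $\Lambda'$. Stratify the part of $\Lambda'\cap\{\lambda=0\}$ over $W$. By generic smoothness, every point $(x,y;\xi,0)\in\Lambda'$ over a general $x\in W$ has $\xi|_T=0$, where $T=T_xW$.

Let $(X,y;\xi,\lambda)$ be conormal to a stratum of a ball $B(c,\rho')\subset b$. Lift it to the conormal variety of the graph and pass to the coordinates of $B(a,\rho)$. This multiplies $\lambda$ by $s^{\rho'-\rho}$, so the residue becomes $(x,y;\xi,0)\in\Lambda'$. Hence $\xi|_T=0$, and the stratum is $T$-invariant.

\smallskip
\emph{Step 2. Suppose that $B(c,\rho)$ lies in a $d$-trivial ball and that $\rho$ is not a bend of $c$. With $c$ as origin, each stratum of $B(c,\rho)$ is invariant under $(x,y)\mapsto(\nu x,\nu^qy)$ for some $q\in\Q$.}

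We increase the level through the finitely many values at which the strata change. At very negative levels the only stratum is $\C^N\times\{0\}$. Suppose the strata at levels just below $\eta$ are invariant under scaling of $x$, and let $C$ be a stratum at level $\eta$, with center $W$. By (D), $C^\uparrow$ and $W$ are invariant under scaling of $x$.

If $C$ is not critical, then $C=C^\uparrow$ and we take $q=0$. If $\dim W=d$, then $W=T$ and $C$ is a product with $T$, so again $q=0$. Otherwise $\dim W\ge d+1$. Near $(\rho,\eta)$ the set that defines the bends lies in a line through $(\rho,\eta)$ of some rational slope $q$. By (D) and the defining property of $\Phi$, Lemma \ref{le:max} applies.

The degeneration of each $T^*_C$ in the direction $(0,1)$ is now invariant under separate scalings of $x$ and $y$. So the inductive assumption holds at levels just above $\eta$.

\smallskip
\emph{Step 3. Let $b$, of depth $\rho$, be $d$-trivial and $\eta$-critical. If $c\in b$ has no bend in $(\rho,\rho')$, then $\eta$ is a critical level of $B(c,\rho')$.}

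Consider the set of depths $\rho''>\rho$ for which $\eta$ is critical for $B(c,\rho'')$. It contains an interval $(\rho,\rho+\delta)$. It is closed, since invariance under scaling of $y$ passes to degenerations.

Suppose it contains $(\rho,\rho'')$, with $\rho''<\rho'$. Then $B(c,\rho'')$ has a stratum $C$ at level $\eta$ such that the degeneration of $T^*_C$ in the direction $(-1,0)$ is not invariant under scaling of $y$. This forces $q=0$ in Step 2. So $C$ is critical and $C_{(1,0)}=C$, and by (D) the set extends beyond $\rho''$. This proves Step 3.

\smallskip
\emph{Step 4. Construction of $\Phi^d$.}

Let $b$ be an open ball of depth $\rho$. A closed ball in $b$ is \emph{terminal} if it is of one of two kinds:
\begin{itemize}
\item $B(c,\rho')$, where $c$ has no bend in $(\rho,\rho')$ and every point of $B(c,\rho')$ has a bend at $\rho'$;
\item $B(c,2\rho)$, where $c$ has no bend greater than $\rho$.
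\end{itemize}
Terminal balls exist. Indeed, among the balls $B(c,\rho')\subset b$ with $\rho'\le\infty$ and no bend in $(\rho,\rho')$, there is a minimal one by Zorn's lemma, and it gives a ball of one of the two kinds.

Put $\Psi_0=\Phi$ and
$$\Psi_{j+1}(B)=\Phi(B)\cup\bigcup_{b}\ \bigcap_{B'\text{ terminal in }b}\Psi_j(B'),$$
where $b$ runs over the open balls in $B$ of the same depth as $B$. These sets satisfy (1). They are finite because definable maps $\C^N\to\Gamma$ have finite image.

We claim that $\eta\in\Psi_j(B)$ if one such $b$ is $d$-trivial and $\eta$-critical, and all its points have fewer than $j$ bends greater than $\rho$. Let $B'$ be terminal in $b$. We show by induction that $\eta\in\Psi_{j-1}(B')$.

If $B'$ is of the first kind, then $\eta$ is critical for $B'$ by Step 3. By Step 1, $B'$ contains an $\eta$-critical open ball of the same depth. That ball is $d$-trivial, and its points have fewer than $j-1$ bends left, so the induction applies.

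If $B'$ is of the second kind, then $\eta$ is critical for $B(c,\rho')$ for all $\rho'>\rho$. For large $\rho'$ the rescaled map is constant modulo $\mm$, so its stratum has center $\C^N$ and $\eta\in\Phi(B(c,\rho'))$. As there are no bends, $\eta\in\Phi(B')$.

This proves the claim. By Step 1 we can take $\Phi^d=\Psi_j$ with $j$ larger than the bound on the number of bends.
\end{proof}

A \emph{family} over a smooth affine complex variety $S$ is a map $G(x,t)=G_t(x)$, polynomial in $x$, whose coefficients are linear combinations over the valued field of regular functions on $S$. Local coordinates at $o\in S$ identify the set $\mu(o)$ of points with residue $o$ with $\mm^k$. The coefficients then become combinations of algebraic power series, which are definable functions. In the next proposition we allow as coefficients their restrictions to lines $c+te$, with $c\in\mm^k$, $e\in\C^k$ and $t\in\mm$.

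\begin{proposition}\label{pr:covector}
Let $B$ be a closed ball of depth $\rho>0$ and let $\tau>0$. Suppose that, for every $\tau'$ near $\tau$, infinitely many of the open balls of depth $\tau'$ in $\{v(t)=\tau'\}$ contain a point $t$ with $\Phi_{G_t}(B)=\Phi_{G_0}(B)$. Then at any point $(x,0)$ with $x\in B$ and $v(G(x,0))\ge0$, every covector $\lambda\ne0$ satisfies
\begin{equation}\label{eq:cov}
v(\lambda\,\partial_tG)+\tau>\min\bigl(v(\lambda\,\partial_xG)+\rho,\ v(\lambda)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
By transfer we may work over $H$, with $B=B(0,\rho)$. Put $\Sigma=\Phi_{G_0}(B)$. Truncating the series in $t$ at a high order changes neither \eqref{eq:cov} nor the strata of $B$ for $G_t$ at levels $\le1$, as long as $v(t)\ge\tau/2$. So we may assume that $G$ is polynomial and that, for the given points $t$, its critical levels $\le1$ lie in $\Sigma$.

We claim that for $\eta\le0$ the limit strata of $s^{-\eta}G(s^\rho X,s^\tau U)$ are products with the $U$-line. We increase $\eta$ as in Step 2. The property passes to levels just above $\eta$, so let $C$ be a stratum at level $\eta$ with $C^\uparrow$ a product. We may assume that $C$ is critical. Its center $W$ is a product. We apply Lemma \ref{le:max} with $x'=U$ and $q=0$.

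Let $C'$ be a component of $C_{(\alpha,\beta)}$ with center $W$, where $\alpha\beta\ne0$. By (D) it is a limit stratum for the values $\tau'=\tau+\delta\alpha$ and $\eta'=\eta+\delta\beta\notin\Sigma$. Take a general $U_1\in\C$ and any $t$ with $\res(s^{-\tau'}t)=U_1$. A general conormal vector of the slice $C'\cap\{U=U_1\}$ is the restriction of a conormal vector of $C'$. By (R2) the latter lifts to a conormal vector of the graph over $t$. So the components of the slice are strata of $B$ for $G_t$ at level $\eta'$. By hypothesis they are noncritical for infinitely many $U_1$, and hence $C'$ is not critical.

The lemma shows that $C$ is invariant under scaling of $U$. Since $C\not\subset\{U=0\}$, it is a product. This proves the claim.

At level $0$, the $dU$-component of an integral conormal vector of the graph therefore lies in $\mm$. Applied to a multiple of $(-s^\rho\lambda\,\partial_xG,-s^\tau\lambda\,\partial_tG,\lambda)$, this gives \eqref{eq:cov}.
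\end{proof}

\section{Lipschitz vector fields}\label{sec:fields}

From now on we work in $K$, where the theorems of analysis apply to internal objects. A \emph{neighborhood} always contains a ball of positive real radius. We use \emph{overspill}: an internal property that holds for all infinite positive integers holds for some finite one.

We need the following theorem \cite[Theorem 1.1]{FS}.

\begin{theorem}[Fefferman--Shvartsman]\label{th:FS}
Assign to each point of a metric space a nonempty compact convex subset of $\R^l$. If there is an $R$-Lipschitz selection on every subset with at most $2^l$ points, then there is a $\gamma R$-Lipschitz selection on the whole space, where $\gamma$ depends only on $l$.
\end{theorem}

\begin{definition}
Let $G\co K^n\to K^r$ be a polynomial map, or a family regarded as a map on its total space. An internal vector field $V$ on a neighborhood of $p\in\C^n$ is \emph{admissible} if, for some finite $R$, it is bounded by $R$, is $R$-Lipschitz, and satisfies $|dG\cdot V|\le R|G|$. The vectors $\res V(p)$ form a complex subspace $T(G,p)\subset\C^n$.
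\end{definition}

Combinations of admissible fields with bounded Lipschitz coefficients are admissible. By Gronwall's inequality, their flows are bi-Lipschitz with finite constants and preserve $v\circ G$. One may also impose admissibility for several maps at once, and the next two lemmas hold unchanged in that case.

Let $m=4^n$. For distinct points $x_1,\dots,x_m\in\mu(p)$ with $G(x_i)\ne0$, choose scalars with $v(\alpha_i)=v(G(x_i))$ and $v(\beta_{ij})=v(x_i-x_j)$. Put
\begin{equation}\label{eq:tuple}
\bG(y_1,\dots,y_m)=\Bigl(\frac{G(y_i)}{\alpha_i},\ \frac{y_i-y_j}{\beta_{ij}}\Bigr)_{i,\ j\neq i},\qquad A=d\bG(x_1,\dots,x_m).
\end{equation}
A \emph{witness} is such a tuple together with a covector $\lambda$ satisfying $v(\lambda)>0$ and $v(\lambda A)\ge0$. It defines the linear form $w\mapsto\res(\lambda A)(w,\dots,w)$ on $\C^n$.

\begin{lemma}\label{le:tuples}
The following are equivalent:
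\begin{enumerate}
\item $w\in T(G,p)$;
\item for every tuple there is $\xi\in(w+\mm^n)^m$ with $v(A\xi)\ge0$;
\item the form of every witness vanishes on $w$.
\end{enumerate}
In particular $T(G,p)$ is first-order definable.
\end{lemma}

\begin{proof}
Diagonalizing $A$ over $\OO$ shows that (2) and (3) are equivalent, and (1) clearly implies (2). Assume (2) and fix a real $\epsilon>0$. For infinite $R$, the convex sets
$$\{\xi\mid|\xi-w|\le\epsilon,\ |dG(x)\xi|\le R|G(x)|\}$$
have an $R$-Lipschitz selection on any $m$ points $x$ with $|x-p|\le1/R$ and $G(x)\ne0$. By overspill this holds for some finite $R$. Theorem \ref{th:FS} and extension by continuity give an admissible field within $\epsilon$ of $w$. Since $T(G,p)$ is closed, (1) follows.
\end{proof}

Call $B(a,\delta)$ \emph{conical about $a$} if, for the map $G'(x)=G(a+\epsilon x)$ with $v(\epsilon)=\delta$, one has $x\in T(G',x)$ for all $x\in\C^n$. Part (a) of the next lemma is a form of Mostowski's generic Lipschitz triviality \cite{Mo}.

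\begin{lemma}\label{le:generic}
Let $G$ be a polynomial map.
\begin{itemize}
\item[(a)] If $W\subset\C^n$ is irreducible, then $T_pW\subset T(G,p)$ for general $p\in W$.
\item[(b)] The number of depths $\delta$ for which $B(a,\delta)$ is not conical about $a$ is bounded independently of $a$.
\end{itemize}
\end{lemma}

\begin{proof}
By transfer we may assume that $G$ and $a$ are defined over $P$, and check condition (2) of Lemma \ref{le:tuples} in $H$. Let $D$ be a derivation of $H$ that kills the coefficients of $G$ and satisfies $v(Dz)\ge v(z)$. Then the vectors $\xi_i=Dx_i$ satisfy $v(A\xi)\ge0$, because $dG(x_i)\xi_i=D(G(x_i))$.

For (a), let $k_0\subset\C$ be a countable field over which $W$ and the series occurring in $G$ are defined. If $p\in W$ is generic over $k_0$ and $w\in T_pW$, some derivation of $\C$ over $k_0$ takes $p$ to $w$. Let it act on the coefficients of series. The constructible set where (a) holds is thus dense in $W$.

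For (b), let $\delta$ be irrational. Choose a $\Q$-linear map $\phi\co\R\to\Q$ with $\phi(1)=0$ and $\phi(\delta)=1$, and put $D(\sum c_\gamma s^\gamma)=\sum\phi(\gamma)c_\gamma s^\gamma$. For $X$ with residue $x$, the vector $s^{-\delta}D(a+s^\delta X)=X+DX$ has residue $x$. So $B(a,\delta)$ is conical about $a$. The exceptional depths form a definable subset of $\Q$. Such a set is finite, and its size is bounded as $a$ varies.
\end{proof}

\begin{theorem}\label{th:isometry}
For a family $G$ over $(S,o)$ and a point $p\in\C^n$, the following are equivalent:
\begin{enumerate}
\item for every $t\in\mu(o)$ there is an isometry of $\mu(p)$ onto itself carrying $v\circ G_o$ to $v\circ G_t$;
\item the projection $T(G,(p,o))\to T_oS$ is onto.
\end{enumerate}
\end{theorem}

We then say that the family is \emph{trivial at $p$}. By (2), this is a first-order condition.

\begin{proof}
If (2) holds, the coordinate fields of $S$ have admissible lifts, and their flows give (1).

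Assume (1). We may suppose $G_o\ne0$. Fix a coordinate vector $e$ of $S$ and distinct points $z_i=(x_i,c_i)\in\mu(p)\times\mu(o)$, $i=1,\dots,m$, with $G(z_i)\ne0$. Suppose for the moment:
\begin{itemize}
\item[($*$)] For each $t\in\mm$ there are isometries $g_i$ of $\mu(p)$ carrying $v\circ G_{c_i}$ to $v\circ G_{c_i+te}$, with $v(g_ix-g_jx)\ge v(c_i-c_j)$ for all $x$.
\end{itemize}
Put
$$\bG_t(y_1,\dots,y_m)=\Bigl(\frac{G(y_i,c_i+te)}{|G(z_i)|},\ \frac{(y_i-y_j,\,c_i-c_j)}{|z_i-z_j|}\Bigr)_{i,\ j\ne i},$$
and let $B_\rho$ be the closed ball of depth $\rho$ about $(x_1,\dots,x_m)$. The product of the $g_i$ carries $v\circ\bG_0$ to $v\circ\bG_t$, and it preserves $B_\rho$ for small $\rho>0$. So $\Phi_{\bG_t}(B_\rho)=\Phi_{\bG_0}(B_\rho)$ for such $\rho$.

Countably many positive elements of $\Gamma$ have a positive lower bound. Hence, for each $\tau'>0$, the condition imposed on $\tau'$ in Proposition \ref{pr:covector} holds for all small $\rho$. It is a semilinear condition on $(\tau',\rho)$. So the proposition applies with arbitrarily small $\tau$ and suitable $\rho$, and gives
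$$v(\lambda\,\partial_t\bG)\ge\min\bigl(v(\lambda\,\partial_y\bG),v(\lambda)\bigr)\quad\text{for all }\lambda.$$
By duality of lattices, there are $\xi_i\in\OO^n$ with
\begin{equation}\label{eq:finite}
v\bigl(dG(z_i)(\xi_i,e)\bigr)\ge v(G(z_i)),\qquad v(\xi_i-\xi_j)\ge v(z_i-z_j).
\end{equation}

We use this twice. If all the $c_i$ are equal, ($*$) follows from (1). By overspill and Theorem \ref{th:FS}, each nearby fibre then carries a Lipschitz field $\xi_t$ with $|dG\cdot(\xi_t,e)|\le R|G|$, and the bounds and the neighborhood are independent of $t$. The set of such fields is compact and has closed graph in $t$. So $\xi_t$ can be chosen measurably, by the Kuratowski--Ryll-Nardzewski theorem. Doing this for each $e$ and integrating along segments, we obtain for $t,t'\in\mu(o)$ an isometry $k_{t,t'}$ carrying $v\circ G_t$ to $v\circ G_{t'}$, with $v(k_{t,t'}x-x)\ge v(t-t')$.

Now let the $c_i$ be arbitrary. Number them so that those in any one ball are consecutive. Then $v(c_l-c_{l+1})\ge v(c_i-c_j)$ for $i\le l<j$. Put $k_i=k_{c_{i-1},c_i}\circ\dots\circ k_{c_1,c_2}$, and define $k_i'$ in the same way from the points $c_l+te$. The maps $g_i=k_i'\circ k_{c_1,c_1+te}\circ k_i^{-1}$ satisfy ($*$). So \eqref{eq:finite} can be solved for all tuples. Overspill and Theorem \ref{th:FS} give an admissible lift of $e$.
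\end{proof}

\section{Types and rigid balls}\label{sec:types}

\begin{definition}
Two germs $(G,p)$ and $(G',p')$ of polynomial maps over $K$ have the same \emph{type} if, after adding dummy variables, there is an internal homeomorphism $h$ of neighborhoods which is bi-Lipschitz with finite constant, takes $\mu(p)$ to $\mu(p')$, and satisfies $v\circ G'\circ h=v\circ G$. The \emph{classes} of $G$ are the sets of points of $\C^n$ at which $G$ has a given type.
\end{definition}

The standard part of such an $h$ is an ordinary bi-Lipschitz germ which preserves types. Adding a dummy variable multiplies the classes and the spaces $T(G,p)$ by $\C$.

\begin{proposition}\label{pr:classes}\
\begin{itemize}
\item[(a)] In a family $G$ only finitely many types of germs $(G_t,p)$ occur, and each occurs on a constructible subset of $\C^n\times S$.
\item[(b)] Each class $E$ of a polynomial map $G$ is a smooth variety, and $T_pE=T(G,p)$ for every $p\in E$.
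\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $W\subset\C^n\times S$ be irreducible. After shrinking $W$ and replacing $S$ by a subvariety, we may assume that $W\to S$ is a submersion. Embed $S$ in affine space, and apply Lemma \ref{le:generic}(a) to $G$, the equations of $S$ and the equations of $W$. Near a general point of $W$ we get admissible fields that are tangent to $W$ and span its tangent spaces. We can arrange that their $S$-components are constant in local coordinates. Time-dependent combinations of them take fibres to fibres, and move the point along any short path in $W$. So the type is constant on a dense open subset of $W$, and we conclude by Noetherian induction.

(b) Let $p'$ be a general point of a component of the closure of $E$. After adding dummy variables, take an equivalence $h$ from $(G,p)$ to $(G,p')$. Its standard part maps $(E,p)$ to the smooth germ $(E,p')$. So $E$ is locally closed, hence analytic, at $p$. A complex analytic germ that is outer bi-Lipschitz homeomorphic to a smooth germ is smooth \cite{Sa}. Admissible flows preserve $E$, so $T(G,p)\subset T_pE$.

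For the converse, the flows in (a) move $p'$ to every point of $E(K)\cap\mu(p')$. The supremum of the distance from $h(y)$ to $E(K)$, for $y$ in a small neighborhood of $p$ in $E(K)$, is infinitesimal. So for all small $\rho>0$, the balls $B(y,\rho)$ with $y\in E(K)\cap\mu(p)$ are isometric by maps preserving $v\circ G$.

Let $w\in T_pE$ and take a witness $(x_1,\dots,x_m;\lambda)$. Choose such a $\rho$, smaller than $v(\lambda)$ and all $v(x_i-p)$. If $v(t)$ is near $\rho$, then $B(p+tw,\rho)$ meets $E(K)$, since $v(t^2)>\rho$. So Proposition \ref{pr:covector} applies, with $\tau=\rho$, to $\bG(y_1+tw,\dots,y_m+tw)$ on $B(p,\rho)^m$. It gives $v(\lambda A(w,\dots,w))>0$. By Lemma \ref{le:tuples}, $w\in T(G,p)$.
\end{proof}

In particular the codimension of $T(G,p)$ depends only on the type. We call $(G,p)$ \emph{rigid} if $T(G,p)=0$. A polynomial map has finitely many rigid points.

Suppose a linear coordinate $z$ does not vanish on $T(G,p)$. There is an admissible field with $dz(V)=1$. For any $z_0\in z(p)+\mm$, the flows of its multiples identify $(G,p)$ with the \emph{slice} $G|_{z=z_0}$ with one dummy variable added. This identification is the identity on the slice. So the slice has the same type as $(G,p)$, and by repeated slicing we reach a rigid germ.

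An open ball $a+\epsilon\,\mm^n$ is called rigid if the germ of $G(a+\epsilon x)$ at $0$ is rigid.

\begin{lemma}\label{le:tree}
Let $G$ be defined over $P$.
\begin{itemize}
\item[(a)] An open ball that contains a rigid ball is rigid.
\item[(b)] If $B^\circ(a,\rho)$ is rigid, so is $B^\circ(a,\rho+\delta)$ for all small $\delta>0$.
\item[(c)] There is a finite set $Q\subset P^n$ that meets every rigid ball in $\OO^n$.
\end{itemize}
\end{lemma}

\begin{proof}
The substitution $x=a+\epsilon X$ multiplies the matrix $A$ of \eqref{eq:tuple} by $\epsilon$. So a witness $\lambda$ for a smaller ball gives a witness $\epsilon\lambda$ for a larger one, with the same form. This proves (a). Conversely, finitely many witnesses whose forms span the dual space give witnesses $\lambda/\epsilon$ when $v(\epsilon)$ is small. This proves (b).

For (c), the number of rigid open balls of depth $\rho$ in a closed ball of depth $\rho$ is bounded. If there are two, the closed ball is not conical about any of its points. By Lemma \ref{le:generic}(b), each point lies in a bounded number of such closed balls. Together with (a), this bounds the number of pairwise disjoint rigid balls, and hence the number of maximal chains of rigid balls. Over $H$ each chain has a common point. So a finite set $Q$ exists over $H$, and by transfer over $P$.
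\end{proof}

For $a\in Q$, the depths $\delta\ge0$ with $B^\circ(a,\delta)$ rigid form an interval $[0,\delta_a)$. Call $G$ \emph{normalized} if $Q$ can be chosen in $\C[[s]]^n$ in such a way that the finite $\delta_a$, and the nonconical depths about points of $Q$, are integers. This can always be achieved by replacing $s$ with a root of $s$ and rescaling $v$. It has the following consequence.
\begin{itemize}
\item[(N)] Let $G$ be normalized and $(G,p)$ rigid. For $0<\delta<1$, the ball $B(p,\delta)$ is conical about $p$, and $B^\circ(p,\delta)$ is the only rigid ball of depth $\delta$ in $\mu(p)$. The map $G(p+sx)$ and its translates by vectors of $\C^n$ are again normalized.
\end{itemize}
Indeed, $Q\cap\mu(p)$ is nonempty and lies in $B(p,1)$.

\section{Cycles of degenerations}\label{sec:cycles}

In this section all families are over curves and have coefficients in $P$. We also require one component of $G$ to be a nonzero constant. Then $v(dG)\ge v(G)-M$ on $\OO^n$ for some integer $M$, so constant fields show that rigid balls have bounded depth.

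For types $A$ and $A'$ write $A\to_nA'$ if there is a family on $\C^n$ over $(S,o)$, not trivial at $0$, such that $(G_o,0)$ has type $A$ and $(G_t,0)$ has type $A'$ for all $t\ne o$ near $o$.

For this relation it is enough to have a family that is not trivial at a point $p$ of type $A$, and points $(p_j,t_j)\to(p,o)$ with $t_j\ne o$ and $(G_{t_j},p_j)$ of type $A'$. Indeed, by Proposition \ref{pr:classes}(a), we may replace these points by an algebraic curve $(c(u),t(u))$ with smooth parameter space. The family $G(c(u)+x,t(u))$ is not trivial at $0$, by condition (1) of Theorem \ref{th:isometry}.

\begin{theorem}\label{th:cycle}
There is no cycle $A_1\to_nA_2\to_n\dots\to_nA_l\to_nA_1$ with $l\ge1$.
\end{theorem}

We need a counting lemma. A point of a special fibre is \emph{good} if the family is trivial there, and \emph{bad} otherwise. A good point has a neighborhood $U$ of good points, with type-preserving open embeddings $\phi_t$ of $U$ in the nearby fibres. These are the standard parts of admissible flows, and they tend uniformly to the identity as $t\to o$.

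\begin{lemma}\label{le:count}
Consider finitely many families on $\C^n$, each with a sequence of parameters $t_j\to o$, $t_j\neq o$. Assume:
\begin{itemize}
\item for each $j$ and each type, the classes of that type have the same total number of connected components in the special fibres as in the fibres at $t_j$;
\item all these components meet a fixed bounded set.
\end{itemize}
Let $\mathcal B$ be the set of nonrigid bad points if there are any, and the set of all bad points otherwise. If $\mathcal B\ne\emptyset$, there is a cycle of types of points of $\mathcal B$, realized by curves in the given families.
\end{lemma}

\begin{proof}
Let $A$ be the type of a point of $\mathcal B$. As there are finitely many types, it is enough to show that some point of $\mathcal B$ is an accumulation point of points of type $A$ in the fibres at $t_j$. Suppose not.

Let $Z_{j,1},\dots,Z_{j,\kappa}$ be the components of type $A$ in the fibres at $t_j$. After passing to a subsequence, each $Z_{j,\nu}$ stays in one family and converges, in the sense of Kuratowski, to a nonempty closed set $Z_\nu$. This set is disjoint from $\mathcal B$.

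Each $Z_\nu$ contains a good point. This is clear if $\mathcal B$ contains all bad points. Otherwise $A$ is not rigid, so $Z_{j,\nu}$ is connected and unbounded. Then $Z_\nu$ is unbounded and contains a nonrigid point, which is good.

Let $E$ be the class of type $A$ in that special fibre, and $U$ a small ball about the good point. The set $E\cap U$ has finitely many components, and for large $j$ the set $Z_{j,\nu}$ contains the image under $\phi_{t_j}$ of one of them. So $Z_\nu$ meets a component $Y_\nu$ of $E$.

Every point $q\in Y_\nu\cap Z_\nu$ is good, since a bad point of type $A$ lies in $\mathcal B$. Choose a neighborhood $U$ of $q$ with $E\cap U$ connected. For large $j$, the set $Z_{j,\nu}$ contains $\phi_{t_j}(E\cap U)$, which includes all points of type $A$ near $q$. Thus $Y_\nu\cap Z_\nu$ is open and closed in $Y_\nu$, and it meets no other $Z_{\nu'}$.

Hence $Y_1,\dots,Y_\kappa$ are distinct and consist of good points. A bad point of type $A$ lies on a further component, contrary to the first assumption.
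\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cycle}]
We use induction on $n$. If $n=0$, the type determines the value $v(G_t)$. Let $\gamma$ be its generic value. The family is trivial unless the reduction of $s^{-\gamma}G$ vanishes at $o$. So the value strictly decreases along each arrow, and there is no cycle. Now let $n>0$.

\smallskip
\emph{Step 1. There is no cycle of types that are nonrigid in dimension $n$.}

Let $G$ realize $A\to_nA'$ with both types nonrigid. Fix a sequence $t_j\to o$, and a linear coordinate $z$ that vanishes on none of the spaces $T(G_o,0)$ and $T(G_{t_j},0)$. For $z_0\in P\cap\mm$, the family $G|_{z=z_0}$ has type $A$ at $o$ and type $A'$ at $t_j$.

Suppose all these families are trivial at $0$. By transfer, the same holds for every infinitesimal $z_0\in K$. The slices of $G_o$ are isometric to each other. So $G$, regarded as a family with the two parameters $(z,t)$, satisfies condition (1) of Theorem \ref{th:isometry}. By condition (2), $\partial_t$ has an admissible lift, which is a contradiction.

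Hence $A\to_{n-1}A'$, and Step 1 follows from the inductive hypothesis.

\smallskip
\emph{Step 2. Rescaling by $s^\delta$ with $0<\delta<1$.}

Suppose that families $G^1,\dots,G^l$ form a cycle. They are defined over a countable algebraically closed subfield of $\C$. We choose the parameters $t_j\to o$ generic over this field. The fibres of one family at such parameters are conjugate under automorphisms of $\C$, so one root of $s$ serves for all of them. We may therefore assume, for every fibre at $o$ or at $t_j$, that its germ at $0$ has a normalized rigid slice through $0$, and that $B(0,\delta)$ is conical about $0$ for $0<\delta<1$.

Take two of these germs of the same type. Each is equivalent, by a map fixing $0$, to its rigid slice with dummy variables. An equivalence $h$ between the latter takes open balls to open balls of the same depth and type. By (N), the slice component of $h(0)$ has valuation greater than $\delta$ for every $\delta<1$. After a translation of the dummy variables, $v(h(0))\ge1$. So $h$ preserves $B(0,\delta)$ for $0<\delta\le1$. Rescaling and taking standard parts gives a type-preserving homeomorphism of affine spaces.

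The type of $G^i$ at $t_j$ is the type of $G^{i+1}$ at $o$. So the families $G^i(s^\delta x,t)$ satisfy the first assumption of Lemma \ref{le:count}, for every rational $\delta\in(0,1]$.

Let $\delta<1$. By Proposition \ref{pr:classes}(b) the classes are tangent to the Euler field. So the closures of their components are cones, and the second assumption holds as well. By the lemma and Step 1, all nonrigid points of the special fibres are good. By transfer this is true for rescaling by any $\epsilon\in K$ with $0<v(\epsilon)<1$. In particular, after any such rescaling all points $x\ne0$ are good.

Isometries of disjoint balls onto themselves combine to an isometry of their union. So condition (1) of Theorem \ref{th:isometry} gives:
\begin{itemize}
\item[(G)] If all points of $\C^n$ are good for $G^i(s^\delta x,t)$, for one $\delta\in(0,1]$, then $G^i$ is trivial at $0$.
\end{itemize}
If $A_i$ were nonrigid, all points would be nonrigid for $\delta=1/2$, by Lemma \ref{le:tree}(a). They would then be good, and (G) would give a contradiction. So all the $A_i$ are rigid, and the fibres themselves are normalized.

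\smallskip
\emph{Step 3. Rescaling by $s$.}

We check the second assumption of Lemma \ref{le:count} for $G^i(sx,t)$. Consider the following internal property of an integer $R$. Every point $(x,t)$ with $R\le|x|\le1/(Rs)$ and $|t|\le1/R$ has a neighborhood of radius $1/R$ carrying a field $\partial_t+\xi$ that satisfies the three inequalities of admissibility with constant $R|x|$. By Step 2 this holds for infinite $R$. So it holds for some finite $R$.

Glue these fields by a locally finite partition of unity, and take the standard part of the flow. For all small $t$ we obtain a type-preserving embedding $\phi_t$ of $\{|x|\ge2R\}$ in the fibre at $t$. It changes norms by at most a factor $2$, and its image contains $\{|x|\ge4R\}$.

The classes of the special fibre cut $\{|x|\ge2R\}$ into finitely many connected semialgebraic pieces, all of which meet some ball $\{|x|\le R_1\}$. A component of a class in the fibre at $t$ either meets $\{|x|\le4R\}$ or contains the image of one of these pieces. In both cases it meets a bounded set independent of $t$.

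So Lemma \ref{le:count} applies. There are bad points by (G), and they are rigid by Step 1. We obtain a new cycle, formed by families
$$G^i\bigl(s(c(u)+x),\,t(u)\bigr).$$
Their special fibres, and their fibres over generic parameters, are rigid at $0$ and normalized, by (N). We can therefore repeat Steps 2 and 3 without changing $s$. After $j$ repetitions we find a rigid ball of depth $j$ for one of the original maps $G^i_o$. For large $j$ this is impossible.
\end{proof}

\section{Families of constant Lipschitz type}

We return to complex coefficients. Let $F(x,t)$ be an algebraic family of polynomial maps $\C^n\to\C^r$ over a smooth curve, with local coordinate $t$ and with $F(0,t)=0$.

\begin{theorem}\label{th:main}
The following are equivalent:
\begin{enumerate}
\item $F_t$ has the Lipschitz type of $F_0$ for a sequence of values $t\ne0$ tending to $0$;
\item there are a germ of bi-Lipschitz homeomorphism $(x,t)\mapsto(h_t(x),t)$ and a constant $c$, with $h_t(0)=0$ and $c^{-1}|F_0|\le|F_t\circ h_t|\le c|F_0|$;
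\item there are a Lipschitz vector field $V=\partial_t+\xi(x,t)\,\partial_x$ near the origin and a constant $c$, with $\xi(0,t)=0$ and $|dF\cdot V|\le c|F|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given (3), the time-one flow of $tV$, started on the fibre over $0$, defines $h_t$ and proves (2). Clearly (2) implies (1).

Put $\widetilde F=x\otimes F$, so that $|\widetilde F|=|x||F|$, and let $G^M=(\widetilde F,s^M)$. We claim that \emph{if \textup{(3)} fails, then $G^M$ is nontrivial at $0$ for all large $M$}.

Suppose that $G^M$ is trivial for infinitely many $M$. Take a tuple of distinct infinitesimal points $z_i$, defined over $P$, with $\widetilde F(z_i)\ne0$. Choosing $M$ larger than all $v(\widetilde F(z_i))$, we see that \eqref{eq:finite} can be solved for $\widetilde F$ at this tuple. By transfer it can be solved at all such tuples over $K$. Overspill and Theorem \ref{th:FS} give an admissible lift of $\partial_t$. Its standard part is a Lipschitz field $V=\partial_t+\xi\,\partial_x$ with $|d\widetilde F\cdot V|\le c|\widetilde F|$.

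If $F_0=0$, the flow shows that $F=0$, and (3) holds. Otherwise let $\nu$ be the order of $F_0$ at $0$. The flow preserves orders of vanishing, so it takes $0$ to a point where $\widetilde F_t$ has order $\nu+1$. At nearby points $x\ne0$ the order of $\widetilde F_t$ equals that of $F_t$, which is at most $\nu$. So the flow fixes $0$. Hence $\xi(0,t)=0$ and $|\xi|\le c'|x|$. The identity
$$d\widetilde F\cdot V=\xi\otimes F+x\otimes(dF\cdot V)$$
now gives (3). This proves the claim.

If $F_t$ and $F_0$ have the same Lipschitz type, then $(G^M_t,0)$ and $(G^M_0,0)$ have the same type $A$. So if (1) held and (3) failed, we would have $A\to_nA$ for large $M$. This contradicts Theorem \ref{th:cycle}.
\end{proof}

Consider now the space of polynomial germs $(\C^n,0)\to(\C^r,0)$ of degree at most $d$. Say that a Lipschitz type \emph{degenerates} to another if its closure contains a germ of the other type.

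\begin{corollary}\label{cor:order}
Degeneration generates a partial order on the Lipschitz types in this space. Each Lipschitz type is locally closed in the Zariski topology.
\end{corollary}

\begin{proof}
Apply the proof of Proposition \ref{pr:classes}(a) to the two maps $F$ and $x$, and take standard parts of the flows. This shows that there are finitely many Lipschitz types (compare \cite{RV}) and that they are constructible. A degeneration between different types is thus realized by a family over a curve, and (3) fails for that family. By the claim above, a cycle of such degenerations would give, for large $M$, a cycle as in Theorem \ref{th:cycle}. So there is none.

If a type $E$ were not locally closed, some point of $E$ would lie in the closure of $E'\cap\overline E$ for another type $E'$. Then $E$ and $E'$ would degenerate to each other.
\end{proof}

\begin{corollary}\label{cor:whitney}
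Assume condition \textup{(1)} of Theorem \ref{th:main}. Let $Z$ be an irreducible component through the origin of $F^{-1}(0)$, or of one of its iterated singular loci. Then $Z$ contains the $t$-axis, and its regular part satisfies Whitney's conditions along that axis. The multiplicity and the polar multiplicities of $Z$ are constant along the axis near the origin.
\end{corollary}

\begin{proof}
The flows of multiples of $V$ are bi-Lipschitz isotopies that preserve $F^{-1}(0)$. By \cite{Sa} they preserve its iterated singular loci, and so they preserve $Z$. Thus $Z$ contains the axis, and $V$ is tangent to its regular part. At a regular point $(x,t)$, the distance from $\partial_t$ to the tangent space of $Z$ is at most $|\xi|\le c'|x|$. This is Verdier's condition (w). It implies Whitney's conditions, and these imply the constancy of the polar multiplicities \cite{Te}.
\end{proof}

\begin{example}
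For isolated hypersurface singularities, Whitney's conditions imply that Teissier's sequence $\mu^*$ is constant \cite{BS2}. So in any dimension, a jump of $\mu^*$ forces a jump of Lipschitz type. The Brian\c con--Speder family \cite{BS1}
$$x^5+z^{15}+y^7z+txy^6$$
is an instance. For that family the separating sets of \cite{BFN} detect the jump even in the inner metric of the zero set.
\end{example}

\end{document}
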